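\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\BB}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\X}{\mathsf X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Gap probabilities of the Airy$_\beta$ process on several large intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
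\maketitle

\begin{abstract}
For every $\beta>0$, we find the asymptotics of the probability that the Airy$_\beta$ process avoids a large dilate of a finite union of intervals, including the theta function oscillations and the multiplicative constant. We also give a formula that remains uniformly valid when intervals merge and when the rightmost group of points disappears. The case $\beta=2$ proves a conjecture of Blackstone, Charlier and Lenells, without its arithmetic hypotheses.
\end{abstract}

\section{Introduction and statement of results}

The Airy$_\beta$ point process is the scaling limit of the largest points of the Gaussian and Laguerre $\beta$-ensembles. Its points are the negatives of the eigenvalues of the stochastic Airy operator \cite{RRV}. For $\beta=2$ it is the determinantal process with the Airy kernel. We study, as $r\to+\infty$, the probability $F_\beta(r\cI)$ that it has no points in $r\cI$, where
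\[
\cI=(x_{2g},x_{2g-1})\cup\dots\cup(x_2,x_1),\qquad -\infty<x_{2g}<\dots<x_2<x_1\le+\infty .
\]

For $\beta=2$, a half-line was treated in \cite{TW,DIK,BBD}, and a half-line together with one interval in \cite{BCL19,KM}, the constant being found in \cite{KM}. Blackstone, Charlier and Lenells \cite{BCL} treated one bounded interval, up to an undetermined constant. They conjectured a formula for $g$ bounded intervals, under Diophantine and rational independence conditions on the frequencies. For the sine kernel, theta functions first appeared in \cite{DIZ}, and the constant and the merging transition for two intervals are in \cite{FK19,FK}. For general $\beta$, Liu and Zhang \cite{LZ} recently settled the case of a half-line, confirming the prediction of \cite{BEMN}. We consider all $\beta$ and all $g$. Throughout,
\[
b=\beta/2,\qquad \gamma=1/b-1,\qquad \chi=b\gamma^2=b+1/b-2 .
\]

\subsection*{Large gap asymptotics on $g$ intervals}

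A \emph{field} with \emph{walls} $\vec x=(x_1,\dots,x_{2g})$ is a function
\begin{equation}\label{field}
y(z)=\frac{(z-x_0)p(z)}{\sqrt{\cR(z)}},\qquad p(z)=\prod_{k=1}^g(z-z_k),\qquad \sqrt{\cR(z)}=\prod_{j=0}^{2g}\sqrt{z-x_j},
\end{equation}
where $x_0\ge x_1$, $z_k\in[x_{2k},x_{2k-1}]$ and $x_0+2\sum z_k=\sum_{j\ge1}x_j$. It is a Herglotz function (it maps the upper half-plane to itself), and $y=\sqrt z+O(z^{-3/2})$ at infinity. The measure $d\mu=\pi^{-1}\im y(s+i0)\,ds$ lives on the \emph{bands} $B_j=[x_{2j+1},x_{2j}]$, $0\le j<g$, and $B_g=(-\infty,x_{2g}]$. The \emph{masses} are $m_j=\mu(B_j)$, $0\le j<g$. The potential $U(z)=\re\int_{x_{2g}}^zy$ is constant on each band.

Put $U_\circ(s)=\frac23s_+^{3/2}$ and $d\mu_\circ=\pi^{-1}s_-^{1/2}ds$. If $a$ is one of the points $x_j,z_k$, define $e_a$ and $L(a)$ by $|y(z)|\sim e^{L(a)}|z-a|^{e_a}$ as $z\to a$. Set
\begin{gather*}
\cE=\int(U+U_\circ)\,d(\mu-\mu_\circ),\qquad \cH=-\sum_{k=1}^g\int_{x_{2k}}^{z_k}y(s)\,ds,\\
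\cL=\frac{2\chi-1}8\sum_{j\ge1}L(x_j)-\frac{2\chi+1}{24}L(x_0)-\frac\chi4\sum_kL(z_k)-\frac18\sum_{0\le i<j}\log(x_i-x_j).
\end{gather*}
For $0\le i,j,k<g$, let
\[
\BB_{jk}=\frac1{2\pi i}\oint_{B_j}\frac{s^k\,ds}{\sqrt{\cR(s)}},\qquad
\omega_j(z)=\sum_k\frac{z^k(\BB^{-1})_{kj}}{\sqrt{\cR(z)}},\qquad
\TT_{ij}=-\re\int_{x_{2g}}^{x_{2i}}\omega_j .
\]
The matrix $\TT$ is symmetric and positive definite, and $\tau=i\pi\TT^{-1}$ is the period matrix used in \cite{BCL}. As usual, $\theta(\vec z;\tau)=\sum_{\vec k}e^{i\pi\vec k^t\tau\vec k+2\pi i\vec k^t\vec z}$, summed over integer vectors. Let $G$ be the Green function of the complement of the bands, and $\varpi_j$ the harmonic measure of $B_j$. Set
\[
\cG=\sum_{k\ne l}G(z_k,z_l)+\sum_k\lim_{z\to z_k}\big(G(z,z_k)+\log|z-z_k|\big),\qquad
\sigma_j=\mathbf 1_{j\ge1}-\sum_k\varpi_j(z_k).
\]
\emph{Empty bands are deleted in these definitions.} If $m_0=0$, the points $x_0=x_1$ cancel in \eqref{field} and may be $+\infty$. We then omit them and the band $B_0$, so that the matrices have size $g-1$. If $m_j=0$ is prescribed for some $j\ge1$, we join the two adjacent intervals.

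Let $U_*$ be the function that is harmonic off $B_1\cup\dots\cup B_g$, vanishes on this set, and equals $\frac23\re z^{3/2}+O(|z|^{-1/2})$ at infinity. Let $x_*$ be its largest real zero. We call $\vec x$ \emph{admissible} if $x_*>x_2$. By Proposition \ref{prop:eq}, this holds whenever $x_2<0$, and an admissible $\vec x$ has a unique \emph{equilibrium field}, for which $U=0$ on the support of $\mu$ and $U\ge0$ on $[x_1,\infty)$. Finally, with $\gamma_E$ Euler's constant, put
\begin{gather*}
s_\infty=2^{(1-7\chi)/12}\sqrt b\,\mathsf k^3,\qquad t_\infty=2^{(1-\chi)/6}\sqrt b\,\mathsf k^2,\\
\log\mathsf k=b\Big(\frac1{12}-\zeta'(-1)\Big)+\frac{\gamma_E}{12b}-\frac{\log(2\pi b^2)}4+\int_0^\infty\Big(\frac1{e^t-1}-\frac1t+\frac12-\frac t{12}\Big)\frac{dt}{t(e^{bt}-1)} .
\end{gather*}

\begin{theorem}\label{thm:fixed}
Let $\beta>0$ and $g\ge1$.

(a) Let $\vec x$ be admissible. Put $\iota=0$ if $x_1<x_*$ and $\iota=1$ otherwise. With all quantities evaluated at the equilibrium field, as $r\to+\infty$,
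\begin{align*}
\log F_\beta(r\cI)={}&-b\,\cE r^3+(b-1)\cH r^{3/2}+\frac{(3g-2\iota)(\chi-1)}8\log r\\
&+\log\theta\Big(r^{3/2}\vec m-\frac\gamma2\vec\sigma;\frac\tau b\Big)+\mathcal C+O(r^{-3/2}),\\
\mathcal C={}&g\log s_\infty-\iota\log t_\infty+\frac{g-\iota}2\log\frac\pi b+\cL-\frac\chi4\cG-\frac12\log|\det(\TT\BB)| .
\end{align*}
In the boundary case $x_1=x_*$, the error term is $O(r^{-\frac32\min(1,b)})$.

(b) Suppose that $x_{2g}<0$ and $\vec x$ is not admissible. Let $\cI'$ be the largest admissible union of leftmost intervals of $\cI$, let $x_0'$ be the point $x_0$ of its equilibrium field, and let $x=\inf(\cI\setminus\cI')$. Then $x\ge x_0'$, and
\[
\frac{F_\beta(r\cI)}{F_\beta(r\cI')}=\begin{cases}1+O(r^{-\infty}),&x>x_0',\\ F_\beta((0,\infty))+o(1),&x=x_0'.\end{cases}
\]
\end{theorem}

If $x_{2g}\ge0$, then $F_\beta(r\cI)$ plainly tends to $1$ or to $F_\beta((0,\infty))$. So every $\cI$ is accounted for.

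\begin{remark}\label{rem:conj}
For $\beta=2$ we have $\gamma=\chi=0$ and $\mathsf k=e^{\zeta'(-1)}$. The set $\mathcal A$ of \cite{BCL} equals $\{x_1<x_*\}$ and contains $\{x_1<0\}$. Part (a) proves \cite[Conjecture 1.1]{BCL} at every point of $\mathcal A$ and identifies its constant. The case $g=1$, $x_1=\infty$ gives the constant $2^{(1-25\chi)/24}\mathsf k$ of \cite{BEMN,LZ}, and the case $\beta=g=2$, $x_1=\infty$ gives that of \cite{KM}.
\end{remark}

\subsection*{Uniform asymptotics}

The theta function formula breaks down when a band holds only a few points. This happens when two intervals nearly touch, or when $x_1$ approaches $x_*$. The next theorem covers any number of these transitions at once. Let $\cX_\delta$ be the set of $\vec x$ with
\[
|x_j|\le1/\delta,\qquad x_{2k-1}-x_{2k}\ge\delta,\qquad x_*-x_2\ge\delta .
\]
The last condition holds if $x_2\le-\delta$. There is no lower bound on the distances between the intervals.

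Let $P_\beta(\vec x,\vec n)$ be the probability of finding no points in $\cI$, exactly $n_0$ in $[x_1,\infty)$, and exactly $n_j$ in $B_j$ for $1\le j<g$. For the field with walls $\vec x$ and masses $\vec n$, define
\begin{gather}
\Phi=-b\,\cE+(b-1)\cH+\cL-\frac\chi4\widehat\cG-\frac12\log|\det\BB|,\qquad\widehat\cG=\cG+\vec\sigma^{\,t}\TT\vec\sigma,\label{Phi}\\
\mathcal Z(\vec x,\vec n)=\frac{s_\infty}{t_\infty}\,t_{n_0}s_{n_1}\cdots s_{n_{g-1}}\,e^{\Phi}.\notag
\end{gather}
Here $s_n,t_n$ are the explicit products of gamma functions defined in \eqref{st}. They satisfy $s_0=t_0=1$, $s_n=s_\infty+O(1/n)$ and $t_n=t_\infty+O(1/n)$.

\begin{theorem}\label{thm:unif}
Fix $\beta,g,\delta$. For $\vec x\in\cX_\delta$ with equilibrium masses $\vec m^*$, let $\mathcal W$ be the set of $\vec n\in\{0,1,\dots\}^g$ with $|\vec n-r^{3/2}\vec m^*|_\infty\le r$. For large $r$ and $\vec n\in\mathcal W$ there is a unique field with walls $r\vec x$ and masses $\vec n$. Uniformly in $\vec x\in\cX_\delta$ and $\vec n\in\mathcal W$,
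\begin{align}
P_\beta(r\vec x,\vec n)&=\big(1+O(r^{-3/2})\big)\,\mathcal Z(r\vec x,\vec n),\label{local}\\
F_\beta(r\cI)&=\big(1+O(r^{-3/2})\big)\sum_{\vec n\in\mathcal W}\mathcal Z(r\vec x,\vec n).\label{global}
\end{align}
\end{theorem}

\begin{remark}
We do not treat intervals of length $o(r)$. The meeting of an interval with the soft edge $x_0$ is treated only for fixed $\vec x$, in Theorem \ref{thm:fixed}(b).
\end{remark}

\begin{remark}
The proof uses loop equations \cite{Jo}. Summation over the numbers of points in the bands goes back to \cite{BDE,Sh,BG}, and shrinking the bands to reach Selberg integrals is used in \cite{BG}. Those works concern a fixed compact support, whereas our estimates must be independent of the total number of points and survive the collapse of bands. The Laguerre approximation follows \cite{DIK,LZ}, and \cite{LZ} also obtains a priori bounds from positive association. The moment bound \eqref{moment} is in the manner of \cite{BMP}, and the transport field in that of \cite{BFG}. Formal counterparts of \eqref{Phi} for matrix models are in \cite{Ch1,Ch2}, and a rigorous one for $\beta=2$ and soft edges is in \cite{CFWW}.
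\end{remark}

\paragraph{Outline of the paper.} Section \ref{sec:diff} gives a differential identity for a Laguerre ensemble with walls. Section \ref{sec:first} studies fields. In Section \ref{sec:small} we expand the identity, and in Section \ref{sec:int} we integrate it and obtain \eqref{local}. Section \ref{sec:proofs} completes the proofs. The appendices contain the Selberg integrals and two correlation inequalities.

\section{Differential identity}\label{sec:diff}

Let $N\ge1$, $\hbar>0$, $\Lambda=(2\hbar N)^{2/3}$ and $\kappa=\sqrt\Lambda$. Consider the density
\begin{equation}\label{dens}
\prod_{i<k}(\xi_i-\xi_k)^\beta\prod_ie^{-\beta\kappa\xi_i/\hbar},\qquad\xi_1>\dots>\xi_N>-\Lambda,
\end{equation}
with integral $Z_\circ$. The law of $\hbar^{-2/3}\xi$ does not depend on $\hbar$. By \cite[Theorem 1.4]{RRV}, any fixed number of its first coordinates converge in law, as $N\to\infty$, to the largest Airy$_\beta$ points. These have continuous, indeed log-concave, laws \cite{BKM}.

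Put $x_{2g+1}=-\Lambda$ and $B_g=[x_{2g+1},x_{2g}]$, and let $\ell_j$ be the length of $B_j$. Let $Z$ be the integral of \eqref{dens} over the configurations with $n_0$ points in $[x_1,\infty)$ and $n_j$ points in $B_j$, $1\le j\le g$, where $\sum n_j=N$. Then
\begin{equation}\label{limit}
P_\beta(r\vec x,\vec n)=\lim_{N\to\infty}Z/Z_\circ,\qquad\hbar=r^{-3/2}.
\end{equation}
Write $\mathbb P,\E$ for the corresponding conditional law. We allow $B_j$ to \emph{collapse} to a point $c_j$. By rescaling the points of $B_j$, both $\E$ and $Z\ell_j^{-d(n_j)}$ extend smoothly to $\ell_j=0$, where $d(n)=n+bn(n-1)$. Define
\[
Y(z)=\kappa-\sum_i\frac\hbar{z-\xi_i},\qquad Q=Y^2+\gamma\hbar Y',\qquad Q[v]=\sum_i\Res_{\xi_i}(vQ),\qquad\partial_v=\sum_iv(\xi_i)\partial_{\xi_i},
\]
for $v$ analytic near the points. Coinciding points contribute one residue.

\begin{lemma}\label{lem:diff}
Let the walls move with velocities $\dot x_j=v(x_j)$, where $v(-\Lambda)=0$. Let $X$ be smooth, and suppose that $X,v$ and their derivatives are bounded on the support of $X$. Then
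\begin{equation}\label{diff}
Z^{-1}\frac d{dt}(Z\,\E X)=\E\big[b\hbar^{-2}Q[v]X+(\partial_t+\partial_v)X\big].
\end{equation}
In particular, if a complex $v$ vanishes at the walls, then $\E[Q[v]X]=-b^{-1}\hbar^2\,\E\,\partial_vX$.
\end{lemma}

\begin{proof}
Substitute $\xi_i\mapsto\xi_i+tv(\xi_i)$. The logarithmic derivative of the Jacobian times the density is
\[
\sum_iv'(\xi_i)+\beta\sum_{i<k}\frac{v(\xi_i)-v(\xi_k)}{\xi_i-\xi_k}-\frac{\beta\kappa}\hbar\sum_iv(\xi_i)=b\hbar^{-2}Q[v].\qedhere
\]
\end{proof}

Let $v$ vanish at the walls, let $\Xi=Q[v]$, and let $0\le\phi\le1$ be a cutoff. Apply the lemma to $\bar v$ and $X=\phi^2\Xi|\phi\Xi|^{2q-2}$, for an integer $q\ge1$. H\"older's inequality gives
\begin{equation}\label{moment}
\|\phi\Xi\|_{2q}\le C_q\hbar^2\|\partial_v\phi\|_\infty+C_q\hbar\,\big\|\phi^2(|\partial_v\Xi|+|\partial_{\bar v}\Xi|)\big\|_q^{1/2}.
\end{equation}

\section{Asymptotic analysis: first steps}\label{sec:first}

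\subsection{Regular fields}

We extend the notion of field by a parameter $\epsilon=1/\Lambda\ge0$, replacing $\sqrt\cR$ with $f=\sqrt{1+\epsilon z}\,\sqrt\cR$ in \eqref{field} and in the definition of $\omega_j$. For $\epsilon>0$ we have $y=\kappa-\int\frac{d\mu(s)}{z-s}$, and $\mu$ has total mass $\Lambda^{3/2}/2$. Collapsed bands are allowed and may carry an atom. For now, empty bands are kept as points. We call $B_1,\dots,B_{g-1}$ \emph{inner}, and put $\Pi(z)=(1+\epsilon z)\prod_{j=1}^{2g}(z-x_j)$.

A field is \emph{$\delta$-regular} if
\begin{enumerate}
\item[(i)] $\epsilon,|x_0|,\dots,|x_{2g}|\le1/\delta$ and $x_{2k-1}-x_{2k}\ge\delta$;
\item[(ii)] $\dist(z_k,B_0\cup B_g)\ge\delta$, and $\dist(z_k,B_j)\ge\delta\ell_j$ for inner $j$;
\item[(iii)] $\ell_j\le\delta^{-1}\exp(-\delta m_j^{-1/3})$ for inner $j$.
\end{enumerate}
These fields form a compact set. Constants $c,C$ may depend on $\beta,g,\delta$ and on the order of a moment or an expansion, but never on $N$.

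\begin{lemma}\label{lem:uniq}
Let $y$ be regular. Let $\tilde y$ be a Herglotz function with $\tilde y(+\infty)\ge0$. Suppose that its measure is carried by $B_1,\dots,B_g$ and a compact part of $[x_1,\infty)$, with the same masses $m_0,\dots,m_{g-1}$. If $\mathsf p=\Pi\cdot(\tilde y^2-y^2)$ is a polynomial of degree $<2g$, then $\tilde y=y$. In particular, $y$ is the only field with its parameters $(\epsilon,\vec x,\vec m)$.
\end{lemma}

\begin{proof}
Assume first that all masses are positive. On each interval $(x_{2k},x_{2k-1})$, the function $\tilde y+y$ increases from $-\infty$ to $+\infty$. This gives $g$ zeros of $\mathsf p$. On an inner band, and on $(x_1,\infty)$, the two measures have densities $\pi^{-1}(\tilde y^2)_-^{1/2}$ and $\pi^{-1}(y^2)_-^{1/2}$ and equal masses, so $\mathsf p$ has a zero there. At a collapsed band the double poles cancel, which again gives a zero. Thus $\mathsf p$ has $2g$ zeros and vanishes.

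If $B_j$ is empty, both functions are analytic there, so we cancel the corresponding factors of $\Pi$ and $\mathsf p$ and join the adjacent intervals. The same count applies. When $m_0=0$, the zero in the unbounded interval exists because $(\tilde y+y)(+\infty)>0$.
\end{proof}

\begin{lemma}\label{lem:pert}
For each $\delta$ there are $\vartheta,\delta'>0$ with the following property. Within distance $\vartheta$ of the parameters $(\epsilon,\vec x,\vec m)$ of a $\delta$-regular field, the equations $m_j=-\frac1{2\pi i}\oint_{B_j}y$ have an analytic solution $(x_0,p)$ with bounded derivatives, and $\partial_{m_j}y=-\omega_j$. If the new walls are weakly ordered, $\epsilon,m_j\ge0$ and (iii) holds, this solution is a $\delta'$-regular field. In a regular field, $\ell_0\asymp m_0$, and $|p|\asymp m_j$ on each inner band $B_j$.
\end{lemma}

\begin{proof}
The periods are analytic in all parameters, because the loops stay away from the bands. A variation of $(x_0,p)$ changes $y$ by $((z-x_0)\dot p-\frac12\dot x_0p)/f$. The numerator has degree $<g$, since $x_0+2\sum z_k$ is fixed. If all periods vanish, it has a zero in each of $B_0,\dots,B_{g-1}$ and so is zero. Then $\dot x_0=0$ and $\dot p=0$, as $p(x_0)\ne0$. The implicit function theorem and compactness give the first assertion.

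The sign of $p$, with a lower bound on $|p|$, persists on $B_0$, on $B_g$, and on inner bands longer than a fixed small constant. Hence $m_0$ is a positive multiple, of order one, of $x_0-x_1$. On a short inner band, $m_j$ is the arcsine average of $-y\sqrt{z-x_{2j}}\sqrt{z-x_{2j+1}}$, which is $p$ times a smooth non-vanishing factor. This function therefore equals $m_j+O(\ell_j)$ on $B_j$, and $\ell_j$ is a small fraction of $m_j$ by (iii). So $(-1)^jp\asymp m_j$ on $B_j$. These signs place the zeros of $p$ as required, and the lower bounds give (ii).
\end{proof}

The function $U_j(z)=U(z)+\int_{B_j}\log|z-s|\,d\mu(s)$ is harmonic near a bounded band $B_j$. Averaging against the arcsine law of $B_j$, denoted by a bar, gives
\begin{equation}\label{avg}
U|_{B_j}=m_j\log(4/\ell_j)+\overline{U_j}.
\end{equation}
By the maximum principle, $U_j$ is controlled by its values on a fixed loop around $B_j$. So the first term of \eqref{avg} contains the whole singularity as $\ell_j\to0$.

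\subsection{The equilibrium field}

In this subsection $\epsilon=0$.

\begin{proposition}\label{prop:eq}
(a) If $x_2<0$, then $x_*>0$.

(b) A field with $x_0>x_1$ and $U=0$ on all bands exists if and only if $x_1<x_*$. It is unique, and $x_0>0$. If $x_2<x_*\le x_1$, the equilibrium field has $x_0=x_1$ and $U=U_*$.

(c) If $\vec x$ is admissible, then $x_*\le-x_{2g}/2$. Adding an interval whose left endpoint lies in $(x_1,x_0)$ preserves admissibility.
\end{proposition}

\begin{proof}
Let $E$ be the union of a left half-line and finitely many compact intervals, and define $U_E$ in the same way as $U_*$. Then $U_E=\re\int q/\sqrt{\cR_E}$, where $\cR_E$ is monic and vanishes at the endpoints. The polynomial $q$ is monic, its zeros sum to half the sum of the endpoints, and the integral over each bounded gap vanishes. So $q$ has a zero in each bounded gap, and one further zero $\zeta_E$. The function $U_E$ is negative somewhere to the right of $E$ exactly when $\zeta_E>\max E$. If $\zeta_E\ge\max E$, then $q/\sqrt{\cR_E}$ is Herglotz, so $U_E$ is superharmonic, and convex to the right of $E$. By the maximum principle,
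\begin{equation}\label{comp}
E\subsetneq E',\quad U_{E'}\text{ superharmonic}\quad\Longrightarrow\quad U_E<U_{E'}\text{ off }E .
\end{equation}

Put $E_*=B_1\cup\dots\cup B_g$. Taking $E'=(-\infty,0]$ gives (a). Taking for $E'$ the support of a field as in (b) gives the necessity of $x_1<x_*$, the uniqueness of $x_0$, and the last claim of (c). Since $U_{B_g}(t)=\frac13(2t+x_{2g})\sqrt{t-x_{2g}}$ is at most $U_*(t)$, we get $x_*\le-x_{2g}/2$.

Let $x_1<x_*$ and $E=E_*\cup[x_1,a]$. As $a\downarrow x_1$, the harmonic measure of $[x_1,a]$ tends to zero, so $U_E\to U_*<0$ on $(x_1,x_*)$. Hence $q(a)<0$ for $a$ near $x_1$. For large $a$ we have $\zeta_E=a/2+O(1)$, so $q(a)>0$. Thus $q(a)=0$ for some $a=x_0$. If $x_0\le0$, then \eqref{comp} with $E'=(-\infty,0]$, and Hopf's lemma in the variable $\sqrt{z-x_0}$, would make $U_E$ negative just to the right of $x_0$. So $x_0>0$. The last claim of (b) follows from convexity.
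\end{proof}

\begin{lemma}\label{lem:reg}
The equilibrium fields of $\vec x\in\cX_\delta$ are $\delta'$-regular for some $\delta'>0$, and for inner $j$,
\begin{equation}\label{mlog}
-C\le m_j\log(\ell_j/4)\le-c+Cm_j .
\end{equation}
\end{lemma}

\begin{proof}
We may replace $x_1$ by $\min(x_1,x_*)$. The point $x_0=\sum_{j\ge1} x_j-2\sum z_k$ is bounded. The density of $\mu$ is at least $c$ on $[x_{2g}-2,x_{2g}-1]$, so $U''\ge c$ on each $(x_{2k},x_{2k-1})$. As $U$ vanishes at the ends, $U\le-c$ at the midpoint, and hence at $z_k$. Within distance $\delta/2$ of an endpoint $x$ of an inner band, $|y(t)|\le C(\ell_j|t-x|)^{-1/2}$. Near $x_1$ and $x_{2g}$ this holds with $1$ in place of $\ell_j$. Integration from $x$ to $z_k$ gives (ii).

The function $U_j$ is bounded on $B_j$. It is convex between the midpoints of the two adjacent intervals, where it is at most $-c+Cm_j$. Now \eqref{avg} gives \eqref{mlog}, which implies (iii).
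\end{proof}

\begin{lemma}\label{lem:path}
Let $\vec x\in\cX_\delta$ have equilibrium masses $\vec m^*$. There is a locally Lipschitz path $\vec x(s)\in\cX_\delta$, $0<s\le1$, with $\vec x(1)=\vec x$ and equilibrium masses $s\vec m^*$. The walls $x_{2j}$ are fixed, and the walls $x_{2j+1}$ move weakly to the right as $s$ decreases.
\end{lemma}

\begin{proof}
Suppose $x_1<x_*$. The equilibrium field depends smoothly on the walls, since the equations $U|_{B_i}=0$ have the invertible Jacobian $\TT$ with respect to $\vec m$. Move $x_{2j+1}$ to the right. The variation $\dot U$ is harmonic off the bands and vanishes on them and at infinity. Its only singularity is a negative multiple of $\re(x_{2j+1}-z)^{-1/2}$. So $\dot U<0$, and $\dot\mu>0$ on every other band, including $B_g$. The total mass of $\dot\mu$ is zero.

Hence the matrix $(-\partial m_i/\partial x_{2j+1})_{0\le i,j<g}$ has negative off-diagonal entries and positive column sums. Such a matrix has an inverse with non-negative entries. So the requirement that the masses be $s\vec m^*$ is a differential equation with monotone solution. By \eqref{comp}, $x_*$ does not decrease, and $x_1<x_*\le1/\delta$ as long as $m_0>0$. Thus the solution stays in $\cX_\delta$. By \eqref{mlog} no band collapses, so it exists for all $s>0$.

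If $x_1\ge x_*$, argue in the same way without $B_0$, and put $x_1(s)=\max(x_1,x_*(s))$.
\end{proof}

\section{Small norm problem}\label{sec:small}

In this section $\hbar$ is small, $n_g>N/2$, and $y$ is a $\delta$-regular field with $\epsilon=1/\Lambda$ and masses $m_j=\hbar n_j$. We show that $\Delta=Y-y$ is of order $\hbar$, and expand its moments.

\subsection{An a priori bound}

Let $W(z)=\kappa-\sum_{\xi_i\in B_g}\hbar/(z-\xi_i)$.

\begin{lemma}\label{lem:apriori}
There is a constant $R>1/\delta$ such that $\mathbb P(\xi_1>R\text{ or }W(R)<0)=O(\hbar^\infty)$, and all moments of $W(R)_-$ are bounded.
\end{lemma}

\begin{proof}
Let $z=R_0+i$, with $R_0\ge1+1/\delta$ a large constant. Consider $n_g$ points with the weight of \eqref{dens} and no wall except $-\Lambda$. Let $\tilde W$ be their function $Y$. For $v(t)=(1+\epsilon t)/(z-t)$, the residue theorem gives
\[
\Xi=Q[v]=(1+\epsilon z)\big(\tilde W^2+\gamma\hbar\tilde W'-y_\circ^2\big)(z),\qquad y_\circ^2=\frac{z+2\hbar(N-n_g)/\kappa}{1+\epsilon z}.
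\]
At $z$, the quantities $\tilde W'$, $\partial_v\tilde W$, $\partial_v\tilde W'$, and those with $\bar v$, are $O(\im\tilde W)$. So \eqref{moment} gives $\|\Xi\|_{2q}\le C\hbar(1+\|\tilde W(z)\|_{2q})$, while $|\tilde W(z)|^2\le C(1+|\Xi|)$. Since $\im\tilde W>0$ and $\im y_\circ\ge c$, it follows that $\tilde W(z)-y_\circ(z)=O(\hbar)$ in every $L^q$.

By \cite{RRV}, these points all lie below $1/\delta$ with probability at least $\frac12$. On that event $\tilde W(R_0)\ge\re\tilde W(z)-\im\tilde W(z)$. For large $R_0$ we have $\re y_\circ(z)-\im y_\circ(z)\ge\sqrt\delta/2$.

In the original ensemble, condition on the points outside $B_g$. They and the wall $x_{2g}$ multiply the weight by a non-increasing function. By Lemma \ref{lem:holley}, $W(R_0)$ stochastically dominates $\tilde W(R_0)$ conditioned on the above event. Hence $W(R_0)_-$ has bounded moments, and $W(R_0)\ge\sqrt\delta/4$ with probability $1-O(\hbar^\infty)$. Both facts extend to $R\ge R_0$, because $W$ is increasing.

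If $W(R_0)\ge\sqrt\delta/4$ and $R_0$ is large, the points of $[x_1,\infty)$ have conditional weight $e^{-\beta V/\hbar}$ with $V'\ge\sqrt\delta/8$ on $[R_0,\infty)$. By Lemma \ref{lem:holley} they are dominated by a Laguerre ensemble of $n_0\le C/\hbar$ points on $[R_0,\infty)$. Now use \eqref{tail}.
\end{proof}

\subsection{Inversion of the linear part}

Let $J\subset\{0,\dots,g\}$ consist of $0$, $g$ and the inner $j$ with $\ell_j>0$. We may also include collapsed inner bands of positive mass, and will say when we do. Let $m_*$ be the minimum of $1$ and the masses of the inner bands in $J$. We write $A\prec B$ for $|A|\le Cm_*^{-C}B$.

Fix a small $\eta$. For $\frac12\le\lambda\le2$ and $j\in J$, define disjoint discs $D_j(\lambda)$ on the Riemann sphere:
\begin{itemize}
\item for inner $j$, the $\lambda\eta m_j$-neighbourhood of $B_j$;
\item for $j=0$, the $\lambda\eta$-neighbourhood of $[x_1,R+2]$;
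\item for $j=g$, the $\lambda\eta$-neighbourhood of $(-\infty,x_{2g}]$ together with $\{1/(\lambda\eta)<|z|\le\infty\}$.
\end{itemize}
Let $\Gamma(\lambda)$ be the union of their positively oriented boundaries, and $\Omega(\lambda)$ the bounded domain outside them. By Lemma \ref{lem:pert}, the discs contain no $z_k$, and $|y|\asymp1$ on $\Gamma(\lambda)$. Write $\la h\ra=\frac1{2\pi i}\int_{\Gamma(1/2)}h$ and $|h|_\Gamma=\max_{\Gamma(1)}|h|$.

For $j<g$, let $A_j$ be the loop at distance $\delta/4$ from $B_j$, or from $[x_1,R+2]$ if $j=0$. For $w$ in the discs, put
\begin{equation}\label{K}
K(z,w)=\frac{f(w)}{f(z)(z-w)}-\sum_{j<g}\frac{\omega_j(z)}{2\pi i}\oint_{A_j}\frac{f(w)\,ds}{f(s)(s-w)},\qquad v_z(w)=\frac{K(z,w)}{2y(w)}.
\end{equation}
We have $f/y=\Pi/p$, and $K/f(w)=O(w^{-g-1})$ at infinity by the definition of $\omega_j$. So $v_z$ is holomorphic in the discs, including at $\infty$, except at $w=z$, and it vanishes at the walls. We set $v_z=0$ at the bands outside $J$. As a function of $z$, $K$ has zero periods on the $A_j$. Moreover
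\begin{equation}\label{Kbound}
\int_{\Gamma(1/2)\cup\Gamma(2)}|v_z(w)|\,|dw|\le C,\qquad z\in\Gamma(1).
\end{equation}
This needs an argument only if $z$ is near an inner band $B_j$, where $|f(z)|\asymp m_j$. If $w$ is near the same band, then $|K|\le C/m_j$ and the contour has length $O(m_j)$. Otherwise $f(z)K(z,w)$ is bounded and holomorphic inside $A_j$. The vanishing period makes it $O(\ell_j)$ on $B_j$, hence $O(m_j)$ at $z$.

Assume $\xi_1\le R+2$. Then $\Delta$ is holomorphic in $\Omega(\frac12)$ with zero periods, and $Q-y^2=O(w^{-2})$ at infinity. Hence $\Xi(z):=Q[v_z]=\la v_z(Q-y^2)\ra$. We claim that
\begin{gather}
\Xi(z)=\Delta(z)+\la v_z(\Delta^2+\gamma\hbar Y')\ra,\label{id1}\\
\Pi\cdot(Q-y^2)-2pf\,\Xi\quad\text{is a polynomial of degree }<2g.\label{id2}
\end{gather}
On each $\partial D_j$, the function $K(z,\cdot)$ differs by a constant from one function that is holomorphic in $\Omega(\frac12)$ except for the pole $1/(z-w)$. This function is obtained by taking the loops in \eqref{K} close to the bands. So $\la K(z,\cdot)\Delta\ra=\Delta(z)$, which is \eqref{id1}. Next, with $h=\Pi(Q-y^2)/p$, the product $2f(z)\Xi(z)$ equals $\la h/(z-\cdot)\ra$ plus a polynomial of degree $<g$. The integral is $h(z)$ minus the principal parts of $h$ at the zeros of $p$. This gives \eqref{id2}.

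\begin{proposition}\label{prop:conc}
Let $M=1+|Y(i)|$. For every $q$, the $L^q$ norms of $M$ and of $\hbar^{-1}|\Delta|_\Gamma$ on the event $\{\xi_1\le R+1\}$ are $\prec1$.
\end{proposition}

\begin{proof}
The first two steps are deterministic and assume $\xi_1\le R+2$.

\emph{Step 1: $M\le C(1+W(R)_-+|\Xi|_\Gamma^{1/2})$.} Otherwise there is a sequence along which $M\to\infty$, $W(R)_-=o(M)$ and $|\Xi|_\Gamma=o(M^2)$. Since $m_0,\dots,m_{g-1}$ are bounded, $Y/M$ and $W/M$ converge along a subsequence to the same function $H$, with $|H(i)|=1$. It is non-decreasing on $[R,\infty)$, and $H(R)\ge0$. By \eqref{id2}, $\Pi H^2$ is a polynomial of degree $<2g$, so $H(+\infty)=0$. Thus $H=0$, a contradiction.

\emph{Step 2: if $W(R)\ge0$, then $|\Delta|_\Gamma\to0$ uniformly as $\hbar+|\Xi|_\Gamma\to0$.} Take any such sequence. By Step 1 and compactness, we may assume that the fields converge and that $Y\to\tilde y$. By \eqref{id2} and Lemma \ref{lem:uniq}, $\tilde y$ is the limiting field. So $\Delta\to0$ away from the bands and $[x_1,R+2]$. It remains to treat $\partial D_j(1)$ for an inner $j$ with $m_j\to0$. The part of $\Delta$ due to $B_j$ is $O(\ell_j/m_j)$ there, which tends to zero by (iii). The rest tends to zero by Cauchy's formula on $A_j$.

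\emph{Step 3.} Let $\tilde\phi(\xi_1)$ be a smooth cutoff equal to $1$ below $R+1$ and to $0$ above $R+2$. On the contours, $|Y|\le CM$, and the derivatives of $Y$ are $\prec M$. Hence $|\partial_{v_z}\Xi(z)|+|\partial_{\bar v_z}\Xi(z)|\prec M^2$ for $z\in\Gamma(\frac34)$. By \eqref{moment} and Cauchy's formula,
\[
\big\|\tilde\phi\,|\Xi|_\Gamma\big\|_{2q}\prec\hbar\,(1+\|\tilde\phi M\|_{2q}).
\]
With Step 1, this gives $\|\tilde\phi M\|_{2q}\prec1$ and $\|\tilde\phi|\Xi|_\Gamma\|_{2q}\prec\hbar$.

In \eqref{id1}, take $z\in\Gamma(1)$ and move the integral of $v_z\Delta^2$ to $\Gamma(2)$. This produces a term $\Delta(z)^2/2y(z)$. By \eqref{Kbound} and the maximum principle,
\[
|\Delta|_\Gamma\le|\Xi|_\Gamma+C|\Delta|_\Gamma^2+C\hbar M/m_* .
\]
By Step 2 and Lemma \ref{lem:apriori}, the quadratic term can be absorbed, outside an event whose probability is $\prec\hbar^k$ for every $k$. On that event we use $|\Delta|_\Gamma\le CM$.
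\end{proof}

\subsection{Expansion}

Let $\phi=\phi(\xi_1)$ be a smooth cutoff equal to $1$ below $R$ and to $0$ above $R+1$. Put $\E_\phi X=\E[\phi X]/\E\phi$ and $\X=\Delta/\hbar$. Terms containing $\phi'$ are negligible by Lemma \ref{lem:apriori}. So Lemma \ref{lem:diff} and \eqref{id1} give, up to errors $\prec\hbar^k$ for every $k$,
\begin{align}
\E_\phi\Big[\X(z)\prod_a\X(w_a)\Big]={}&-\E_\phi\Big[\big\la v_z(\gamma y'+\hbar\X^2+\gamma\hbar\X')\big\ra\prod_a\X(w_a)\Big]\notag\\
&-\frac1b\sum_a\E_\phi\Big[\Big\la\frac{v_z\,(y+\hbar\X)}{(w_a-\cdot)^2}\Big\ra\prod_{a'\ne a}\X(w_{a'})\Big].\label{rec}
\end{align}
Each term on the right has fewer factors $\X$ than the left side, or an extra factor $\hbar$. We iterate, using finitely many nested contours between $\Gamma(2)$ and $\Gamma(1)$, and bound the remainder by Proposition \ref{prop:conc}. This expands every moment of $\X$ in powers of $\hbar$.

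Let $v$ be holomorphic and bounded by $1$ on the discs $D_j(2)$, and inside $A_j$ for $j\notin J$. Then $Q[v]$ is $\sum_j\Res_{x_j}vy^2$ plus a contour integral of $v(Q-y^2)$. Therefore
\begin{equation}\label{exp}
\E_\phi Q[v]-\sum_{k=0}^5\hbar^k\alpha_k(v)\prec\hbar^6 .
\end{equation}
The coefficients are finite sums of iterated contour integrals of $v,y,v_z$ and their derivatives. By Lemma \ref{lem:pert} they are smooth in the parameters for fixed $J$, up to $\ell_j=0$. They and their first derivatives with respect to the walls are $\prec1$.

If the masses are rational multiples of $\Lambda^{3/2}$, we can let $\hbar\to0$ with the field fixed, so the $\alpha_k$ are determined by $\E_\phi Q[v]$. Such masses are dense. This has three consequences.
\begin{enumerate}
\item[(A)] The $\alpha_k$ do not depend on the choice of $J$.
\item[(B)] If no occupied band is collapsed, they depend on $v$ only through its values at the walls, by Lemma \ref{lem:diff}.
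\item[(C)] Suppose that $B_j=\{c_j\}$, $v(c_j)=0$, $v'(c_j)=1$, and $v=0$ near the other bands. Then $Q[v]=m_j^2+\gamma\hbar m_j$. So $\alpha_0=m_j^2$, $\alpha_1=\gamma m_j$, and the other coefficients vanish.
\end{enumerate}

\section{Integration of the differential identity}\label{sec:int}

For finite $N$, dilate the picture to $\hbar=1$ and define $\Phi_N$ by \eqref{Phi}, with two changes. The point $x_{2g+1}$ counts as one more wall in $\cR$ and $\cL$, and
\[
\cE=\iint\log\frac1{|s-t|}\,d\mu(s)d\mu(t)+2\kappa\int s\,d\mu(s).
\]
Let $\Phi_N^\circ$ be the same expression for the field $\kappa\sqrt{z/(z+\Lambda)}$ of the unconstrained ensemble. Then
\begin{equation}\label{PhiN}
\Phi_N-\Phi_N^\circ\to\Phi\qquad\text{as }N\to\infty .
\end{equation}
Indeed, a difference of two energies is the integral of the sum of the potentials against the difference of the measures. The contribution of $L(-\Lambda)=\log\Lambda+o(1)$ cancels. The determinant and the last sum in $\cL$ together contribute $-\frac18\log\Lambda$ to both expressions. All other terms converge.

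\subsection{Explicit expression for the first three terms}

\begin{proposition}\label{prop:three}
If no occupied band is collapsed and the walls move at fixed $\hbar,N,\vec n$, then
\[
\dot\Phi_N=b\,(\hbar^{-2}\alpha_0+\hbar^{-1}\alpha_1+\alpha_2).
\]
\end{proposition}

\begin{proof}
At leading order, \eqref{rec} shows that $\X$ has mean $\gamma y_1$ and covariance $\mathsf C/b$, where
\[
y_1(z)=-\la v_zy'\ra,\qquad 2\mathsf C(z,w)=\partial_wK(z,w)-(z-w)^{-2}.
\]
Call a function \emph{odd} if it changes sign across the bands. Taking residues in $\Omega$ gives $y_1=\frac12(\psi-y'/y)$, where $\psi$ is odd and has simple poles of residue $1$ at the $z_k$. Since $y_1$ has zero periods,
\[
\psi(z)=\sum_k\frac1{z-z_k}-\int\frac{d\varsigma(s)}{z-s},\qquad\varsigma(B_j)=\mathbf 1_{j\ge1},
\]
for a signed measure $\varsigma$ on the bands. Both $\psi$ and $\partial_wK$ are determined by their oddness, poles and periods, so we may delete the empty bands.

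By (B) we may choose $v$. Near $B_j$ let $\mathfrak g=\int_{x_{2j}}^zy$. Since the masses are fixed, $\dot{\mathfrak g}$ is single-valued and odd. Take the \emph{transport field} $v=-\dot{\mathfrak g}/y$, which is holomorphic in the discs. Expansion at any endpoint $a$, including $x_0$, gives
\begin{equation}\label{transport}
v(a)=\dot a,\qquad v'(a)=-\dot L(a)/(e_a+1).
\end{equation}
Also $\la vy\Delta\ra=-\la\dot{\mathfrak g}\Delta\ra=0$ by Cauchy's theorem, as $\Delta$ has zero periods. Thus
\begin{equation}\label{Qv}
Q[v]=\sum_j\dot x_j\Res_{x_j}y^2+\gamma\hbar\la vy'\ra+\hbar^2\la v(\X^2+\gamma\X')\ra,
\end{equation}
and $b\alpha_2=\chi\la v(y_1^2+y_1')\ra+\la v\,\mathsf C(z,z)\ra$.

\emph{The term $\alpha_0$.} The measure $\mu$ is a critical point of the energy among signed measures with the given masses on the bands. So $\dot\cE$ can be computed by transporting $\mu$ along $v$, which gives $\dot\cE=-\alpha_0$. Varying the masses in the same way, we record
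\begin{equation}\label{dE}
\partial_{x_j}\cE=-\Res_{x_j}y^2,\qquad\partial_{m_j}\cE=2U|_{B_j},\qquad\partial_{m_i}\partial_{m_j}\cE=2\TT_{ij}.
\end{equation}
These identities pass to the limit $\epsilon=0$.

\emph{The term $\alpha_1$.} The function $y'/y$ has residue $1$ at each $z_k$, and its period around $B_j$, divided by $2\pi i$, is $-\mathbf 1_{j\ge1}$. Hence
\[
\la vy'\ra=-\la\dot{\mathfrak g}\,y'/y\ra=\frac d{dt}\sum_k\int_{x_{2k}}^{z_k}y=-\dot\cH,\qquad b\alpha_1=(b-1)\dot\cH .
\]

\emph{The covariance term.} By \eqref{K}, the first term of $K$ contributes $-f''/4f$ to $\mathsf C(z,z)$. So, near an endpoint $a$,
\[
\mathsf C(z,z)=\frac1{16(z-a)^2}-\frac1{z-a}\bigg(\frac18\sum_{x_j\ne a}\frac1{a-x_j}+\frac14\sum_j\frac{(f\omega_j)(a)}{2\pi i}\oint_{A_j}\frac{ds}{f(s)(s-a)}\bigg)+O(1).
\]
In the last sum we may replace $(f\omega_j)(a)$ by $(f\omega_j)(s)$. The difference is the trace of the nilpotent map $h\mapsto(h(s)-h(a))/(s-a)$ on polynomials. The sum then equals $2\partial_a\log|\det\BB|$. By \eqref{transport},
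\begin{equation}\label{cov}
\la v\mathsf C\ra=-\frac d{dt}\Big(\frac18\sum_{j\ge1}L(x_j)+\frac{L(x_0)}{24}+\frac18\sum_{i<j}\log(x_i-x_j)+\frac12\log|\det\BB|\Big).
\end{equation}

\emph{The mean term.} With $S=(y'/y)'-\frac12(y'/y)^2$ we have
\[
y_1^2+y_1'=\tfrac14\psi^2+\tfrac12y(\psi/y)'-\tfrac12S .
\]
Write $\varsigma$ as the balayage of $\sum\delta_{z_k}$ onto the bands plus a remainder. The remainder has masses $\sigma_j$ and constant potential on each band. This shows that $\widehat\cG$ is the logarithmic energy of $\varsigma-\sum\delta_{z_k}$, without the self-energies of the atoms. Let $\psi_k$ be the constant term of $\psi$ at $z_k$, and let $h_a=\sum_{a'\ne a}e_{a'}/(a-a')$ be that of $y'/y$ at $a$. The variational argument used for $\alpha_0$ gives the first identity below. The other two follow by residues and \eqref{transport}:
\begin{align*}
\la v\psi^2\ra&=-\frac d{dt}\widehat\cG-2\sum_k\dot z_k\psi_k,\\
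\la vy(\psi/y)'\ra=\la\dot y\psi/y\ra&=-\sum_k\big(\dot L(z_k)-\dot z_k(h_{z_k}+\psi_k)\big),\\
\la vS\ra&=\sum_{a\in\{x_j\}}\Big(\frac{e_a(e_a+2)}{2(e_a+1)}\dot L(a)-e_a\dot ah_a\Big).
\end{align*}
Summing over all endpoints and zeros, $\sum e_aL(a)=\sum_{a\ne a'}e_ae_{a'}\log|a-a'|$. Hence $\sum e_a\dot ah_a=\frac12\sum e_a\dot L(a)$, and
\[
\la v(y_1^2+y_1')\ra=\frac14\frac d{dt}\Big(\sum_{j\ge1}L(x_j)-\frac13L(x_0)-\sum_kL(z_k)-\widehat\cG\Big).
\]
Multiplying by $\chi$ and adding \eqref{cov} completes the proof.
\end{proof}

\subsection{Analysis of the remainder}

Put $\rho=\log(Z\,\E\phi)-\Phi_N$, where $Z$ too is evaluated after dilation to $\hbar=1$.

\begin{proposition}\label{prop:rem}
The function $\rho$ extends continuously to collapsed bands. For a motion of the walls through regular fields at fixed $\hbar,N,\vec n$,
\[
\dot\rho\prec\hbar\sum_{j=1}^{2g}|\dot x_j|+\hbar\sum_{j\ge1,\ \ell_j>0}\ell_j^{-1/2}|\dot\ell_j| .
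\]
\end{proposition}

\begin{proof}
Every motion is a combination of translations of inner bands or of $x_1$, for which $v$ is locally constant, and of stretchings. The derivative $\ell_j\partial_{\ell_j}$ corresponds to $v=z-x_{2j+1}$ near an inner $B_j$. For $j=g$ we use $v=(z+\Lambda)(w-x_{2g})/(w-z)$ on $D_g$, with $w=x_{2g}+\delta/2$. For translations, and for $j=g$ when $\ell_g\ge1$, the claim follows from \eqref{diff}, \eqref{exp} and Proposition \ref{prop:three}.

For the other stretchings, keep $j$ in $J$ down to $\ell_j=0$. By (C), $\alpha_k\prec\ell_j$ for $k\ge2$, while $\alpha_0-m_j^2\prec\ell_j$ and $\alpha_1-\gamma m_j\prec\ell_j$. Hence
\[
\ell_j\partial_{\ell_j}\rho\prec\hbar\ell_j+\hbar^4,\qquad\ell_j\partial_{\ell_j}\Phi_N-d(n_j)\prec\hbar^{-2}\ell_j .
\]
The formula in the proof of Lemma \ref{lem:diff} gives $b\hbar^{-2}Q[v]=d(n_j)+O(\hbar^{-2}M\ell_j)$. So also $\ell_j\partial_{\ell_j}\rho\prec\hbar^{-2}\ell_j$. The bound follows from $\min(\hbar^4,\hbar^{-2}\ell_j)\le\hbar\ell_j^{1/2}$.

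In particular $\rho$ extends to $\ell_j=0$. By continuity and (A), Proposition \ref{prop:three} then holds for motions that keep some bands collapsed, once their terms $d(n_j)\log\ell_j$ are subtracted from $\Phi_N$. So the estimate holds for such motions with the minimal $J$.
\end{proof}

\subsection{The constant of integration}\label{sec:path}

We now prove \eqref{local}. Let $\vec x\in\cX_\delta$, $\vec n\in\mathcal W$, $\hbar=r^{-3/2}$ and $\vec m=\hbar\vec n$, and let $N$ be large depending on $r$. Then $|\vec m-\vec m^*|_\infty\le\hbar^{1/3}$. By \eqref{mlog}, $\ell_j\le Ce^{-c/m_j^*}$ for inner $j$. If $n_j\ge1$, then $m_j^*\le Cm_j^{1/3}$, so (iii) holds. If $n_j=0$, then $\ell_j\le Ce^{-c\sqrt r}$, and we collapse $B_j$ without changing $Z$. Lemmas \ref{lem:uniq}, \ref{lem:pert} and \ref{lem:reg} now give a unique field, regular uniformly in $\vec x,\vec n$, both for large $N$ and for $\epsilon=0$.

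We deform the walls in four stages, keeping $N$ and $\vec n$ fixed. Let $\vartheta$ be as in Lemma \ref{lem:pert}, and let $s_0$ be a small constant.
\begin{enumerate}
\item Collapse the inner bands with $\ell_j\le\vartheta$ to their right endpoints, one at a time, in order of increasing mass. While $B_j$ shrinks we have $m_*\ge\min(m_j,c)$. So $\rho$ changes by $O(\hbar m_j^{-C}\ell_j^{1/2})$, which is $O(\hbar)$ by (iii).
\item Let $s$ decrease from $1$ to $s_0$. Replace $(\hbar,\Lambda,\vec m)$ by $(s\hbar,s^{2/3}\Lambda,s\vec m)$, and take the walls $\vec x(s)$ of Lemma \ref{lem:path}, leaving collapsed bands collapsed. The parameters stay within $\vartheta$ of those of an equilibrium field, and (iii) holds as before. So the fields are uniformly regular.
\item Collapse the remaining inner bands, which now have $\ell_j\le\vartheta$.
\item Keep the walls fixed, and decrease $s$ until $B_g$ collapses, that is, until $s^{2/3}\Lambda=-x_{2g}$.
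\end{enumerate}
To see regularity in stage 4, note that the field with these walls, zero masses and $\epsilon=0$ is regular by Lemma \ref{lem:pert}, with a constant independent of $s_0$. The same $(x_0,p)$ gives zero masses for every $\epsilon$, and $-x_{2g}\ge2\delta/3$ by Proposition \ref{prop:eq}(c). So Lemma \ref{lem:pert} applies again if $s_0$ is small.

In stages 2--4 we have $m_*\ge c$. A change $ds$ is a motion of the walls by $dx_j(s)-\frac23x_j\,ds/s$, followed by a dilation. The dilation affects $\rho$ only through the cutoff, by $O((s\hbar)^\infty)|ds|/s$. In Proposition \ref{prop:rem} the small parameter is now $s\hbar$, and the $x_j(s)$ are monotone and bounded. Hence \emph{$\rho$ changes by $O(\hbar)$ along the whole path, uniformly in $N$}.

It remains to evaluate $\rho$ at the end. Dilate to $\hbar=1$ and delete the empty bands; if $n_0=0$, omit the terms below that involve it. The points $c_1,\dots,c_g,x_1$ are at mutual distances $\asymp\Lambda$, and $x_1-z_k\asymp\Lambda$. The potential acting on the top $n_0$ points is convex, with slope
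\[
\kappa'=\kappa-\sum_{j\ge1}\frac{n_j}{x_1-c_j}\asymp\kappa
\]
at $x_1$. It is linear up to $O(1/N)$ on the scale $\ell_0\sim2n_0/\kappa'$. Thus $\mu$ is asymptotically an arcsine law on each $B_j$, $j\ge1$, and a Marchenko--Pastur law on $B_0$.

Let $\cE_{\rm pt}$ be the energy, without self-energies, of charges $n_j$ at $c_j$ and $n_0$ at $x_1$. Let $\simeq$ denote equality up to $o(1)$ as first $\ell_1,\dots,\ell_g\to0$ and then $N\to\infty$. With $S_n,T_n$ from Appendix \ref{app:selberg}, and unmarked sums over $1\le j\le g$,
\begin{gather*}
\log Z\simeq-b\,\cE_{\rm pt}+\log\big(T_{n_0}\kappa'^{\,-d(n_0)}\big)+\sum\log\big(S_{n_j}\ell_j^{d(n_j)}\big),\\
\cE\simeq\cE_{\rm pt}+n_0^2\Big(\frac32+\log\frac{2\kappa'}{n_0}\Big)+\sum n_j^2\log\frac4{\ell_j},\\
\cH=\int\log\frac{|y|}{e\kappa}\,d\mu\simeq n_0\log\frac{\kappa'}\kappa+\sum n_j\log\frac{4n_j}{e\kappa\ell_j}.
\end{gather*}
The exact formula for $\cH$ follows by integrating $\log|y/\kappa|=\sum_ae_a\log|s-a|$, using $\sum_a e_a=0$, $\kappa\sum_ae_aa=N$ and $\sum_ae_aU(a)=-\cH$.

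Next, $e^{L}\sim n_j/\sqrt{\ell_j}$ at both ends of $B_j$, while $e^{L(x_1)}\sim\kappa'\sqrt{\ell_0}$ and $e^{L(x_0)}\sim\kappa'/\sqrt{\ell_0}$. The residue of $y$ at $c_j$ gives $\kappa\prod_k|c_j-z_k|\sim n_j\prod_{i\ne j}|c_j-c_i|$. We combine this with the description of $\widehat\cG$ as an energy, to which the small neutral band $B_0$ contributes $o(1)$. We also evaluate $\det\BB$ by residues at the $c_j$, using that the periods sum to zero. The results are
\[
\widehat\cG+\sum_kL(z_k)\simeq\sum\log\frac{4n_j}{\ell_j},\qquad
4\log|\det\BB|+\sum_{i<k}\log(x_i-x_k)\simeq\log\ell_0+\sum\log\ell_j .
\]
So the last three terms of \eqref{Phi} add up to $\frac{\chi-1}6\log(2n_0)+\sum\big(\frac{\chi-1}4\log n_j-\frac\chi2\log2\big)+o(1)$. Comparison with \eqref{st} yields
\[
\rho\simeq N\log(A_\beta\kappa^{b-1})+\log(t_{n_0}s_{n_1}\cdots s_{n_g}).
\]
For the unconstrained ensemble the same computation is exact, and gives $\log Z_\circ-\Phi_N^\circ=N\log(A_\beta\kappa^{b-1})+\log t_N$. Subtract and let $N\to\infty$, so that $s_{n_g}\to s_\infty$ and $t_N\to t_\infty$. By \eqref{limit} and \eqref{PhiN}, this proves \eqref{local}.

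\section{Proofs of Theorems \ref{thm:fixed} and \ref{thm:unif}}\label{sec:proofs}

We write $\hbar=r^{-3/2}$, $\vec\nu=\vec m^*/\hbar$ and $\vec u=\vec n-\vec\nu$.

\subsection{Proof of Theorem \ref{thm:unif}}

We must show that the terms outside $\mathcal W$ are negligible. First, for $\vec n\in\mathcal W$,
\begin{equation}\label{crude}
\log P_\beta(r\vec x,\vec n)=-b\hbar^{-2}\cE(\hbar\vec n)-(b-1)\sum n_j\log\ell_j+O(\hbar^{-1}),
\end{equation}
where sums run over the occupied inner bands. Here $\cE(\vec m)$ refers to the analytic family of Lemma \ref{lem:pert} with walls $\vec x$, in which $\mu$ may be signed. Collapsing an empty band changes it by $O(\ell_j)$, by \eqref{dE}.

To check \eqref{crude}, recall that $\dist(z_k,B_j)\ge cm_j\ge c\hbar$. By \eqref{avg}, $\cH=-\sum m_j\log\ell_j+O(1)$. The energy $\widehat\cG$ is $-\sum_k\int_{x_{2k}}^{z_k}\psi$ with the logarithmic divergences at the $z_k$ removed. So the same averaging gives $\widehat\cG=-\sum\log\ell_j+O(\log r)$. Finally $\cL=-\frac\chi4\sum\log\ell_j+O(\log r)$ and $|\det\BB|\asymp1$. The logarithms in $\cL-\frac\chi4\widehat\cG$ cancel, and \eqref{crude} follows from \eqref{local}.

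By \eqref{avg} and \eqref{dE}, the function $\cE(\vec m)+\sum_{j=1}^{g-1}m_j^2\log\ell_j$ is uniformly Lipschitz. Put $\tilde n_j=\sqrt{d(n_j)/b}=n_j+O(1)$. Then the right side of \eqref{crude} is $-b\hbar^{-2}\cE(\hbar\tilde n)+O(\hbar^{-1})$.

The matrix $\TT^{-1}=(\frac1{2\pi}\int\nabla\varpi_i\cdot\nabla\varpi_j)$ is bounded, by Dirichlet's principle, because the bands are $\delta$-separated. Hence \eqref{dE} gives $\cE(\vec m)\ge\cE(\vec m^*)+c|\vec m-\vec m^*|^2$ for non-negative masses near $\vec m^*$. Let $n_j^0$ be the largest integer with $\tilde n_j^0\le\nu_j$. The Lipschitz bound gives $\cE(\hbar\tilde n^0)\le\cE(\vec m^*)+C\hbar$. Therefore
\begin{equation}\label{window}
P_\beta(r\vec x,\vec n)\le P_\beta(r\vec x,\vec n^0)\exp\big(Cr^{3/2}-c|\vec n-\vec n^0|^2\big),\qquad\vec n\in\mathcal W .
\end{equation}

Pass to the coordinates $k_j=n_0+\dots+n_{j-1}$, and let $\pi(\vec e\,)$ be the ratio of the probabilities at $\vec k^0+\vec e$ and at $\vec k^0$. Lemma \ref{lem:convex} gives $\pi(\vec e\,)\le\pi(\vec e_+)\pi(-\vec e_-)$ and, for $\vec e\ge0$,
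\[
\pi(\pm\vec e\,)\le\pi\big(\pm(\vec e\wedge a)\big)\,\pi\big(\pm(\vec e-a)_+\big).
\]
Take $a=\lfloor r/4\rfloor$ and iterate. This bounds $\pi(\vec e\,)$ by a product of values at vectors of sup norm at most $a$. At least $\lfloor|\vec e\,|_\infty/a\rfloor$ of these have norm exactly $a$, and at most two have smaller norm. By \eqref{window},
\[
\pi(\vec e\,)\le\exp\big(Cr^{3/2}-cr^2\lfloor|\vec e\,|_\infty/a\rfloor\big).
\]
So the terms outside $\mathcal W$ have relative weight $O(e^{-cr^2})$. This proves \eqref{global}.\qed

\subsection{Proof of Theorem \ref{thm:fixed}(a)}

Dilation by $r$ multiplies $\vec m$ and $\cH$ by $r^{3/2}$, $\cE$ by $r^3$, and $\det\BB$ by $r^{-(g-\iota)^2/2}$. It adds $(\frac12-e_a)\log r$ to $L(a)$ and $g\log r$ to $\cG$, and it fixes $\TT$ and $\vec\sigma$. This produces the stated coefficient of $\log r$.

Let $x_1<x_*$. Since $-\re\int_{x_{2g}}^z\omega_j=\sum_i\TT_{ij}\varpi_i(z)$, we have $\partial_{m_j}\cH=\sum_k\int_{x_{2k}}^{z_k}\omega_j=(\TT\vec\sigma)_j$. By \eqref{dE} and Taylor's formula, the part of $\Phi$ that depends on $\vec u$, together with the term $-\frac\chi4\vec\sigma^{\,t}\TT\vec\sigma$, equals
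\[
-b\Big(\vec u+\frac\gamma2\vec\sigma\Big)^t\TT\Big(\vec u+\frac\gamma2\vec\sigma\Big)+O\big(\hbar(1+|\vec u|^3)\big).
\]
On $\mathcal W$ we have $\hbar|\vec u|\to0$, so the remainder changes the sum by a factor $1+O(\hbar)$. So does the replacement of $s_{n_j},t_{n_0}$ by their limits. The result now follows from Poisson's formula
\[
\sum_{\vec n\in\mathbb Z^g}e^{-b(\vec n-\vec a)^t\TT(\vec n-\vec a)}=\frac{(\pi/b)^{g/2}}{\sqrt{\det\TT}}\,\theta(\vec a;\tau/b).
\]

Let $x_*\le x_1<\infty$. The terms with $n_0=0$ are summed in the same way, in dimension $g-1$. For the others, \eqref{avg} gives
\[
U|_{B_0}=U_*(x_1)+m_0\log(1/m_0)+O(|\vec m-\vec m^*|).
\]
When $n_0$ is raised from zero, $\cH$ changes by $O(m_0)$. The last three terms of \eqref{Phi} change, after dilation, by $\frac{\chi-1}6\log n_0+O(1)$. So $\mathcal Z$ is multiplied by at most
\[
\exp\Big(-\frac{\beta n_0U_*(x_1)}\hbar-bn_0^2\log\frac1{\hbar n_0}+Cn_0|\vec u|\Big).
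\]
Summing over $1\le n_0\le r$, and against the Gaussian weight in the other variables, gives a relative contribution $O(\hbar^be^{-\beta U_*(x_1)/\hbar})$. Here $U_*(x_1)>0$ unless $x_1=x_*$. Finally, the probability for $x_1=\infty$ is the sum of the terms with $n_0=0$ for $x_1=x_*+1$.\qed

\medskip
To justify Remark \ref{rem:conj}, note that the system defining $\mathcal A$ in \cite{BCL} asks for the field of Proposition \ref{prop:eq}(b). In their notation, $q=-(z-x_0)p$ and $\Omega_j=2\pi m_j$. By homogeneity and \eqref{dE}, $-3\cE=\sum x_j\Res_{x_j}y^2$, which is the coefficient of $z^{-2}$ in $y^2$ at infinity. Expanding, with sums over $0\le j\le2g$,
\[
-\cE=\frac19\sum x_j^3-\frac1{36}\Big(\sum x_j\Big)^3-\frac{q_{g-1}}3\sum x_j-\frac23q_{g-2}.
\]
This is the constant $c$ of \cite[Conjecture 1.1]{BCL}.

\subsection{Proof of Theorem \ref{thm:fixed}(b)}

The inequality $x\ge x_0'$ follows from Proposition \ref{prop:eq}(c). We work with the walls of $\cI'$ and condition on $\vec n\in\mathcal W$. Since the walls are fixed, $m_*\ge c$.

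For each $\vartheta>0$ we have $\mathbb P(\xi_1>x_0+3\vartheta)=O(\hbar^\infty)$. To see this, let $k=\min(n_0,\lfloor\vartheta'/\hbar\rfloor)$ with $\vartheta'$ small. By Lemma \ref{lem:apriori} and Proposition \ref{prop:conc}, with probability $1-O(\hbar^\infty)$ we have $\xi_1\le R$ and $|\Delta|_\Gamma\le\sqrt\hbar$. Then $\hbar\sum\delta_{\xi_i}$ is weakly close to $\mu$ on $[x_1,R]$. So $\xi_{k+1}\le x_0+\vartheta$, and the potential acting on the top $k$ points has slope at least $\frac12y(x_0+2\vartheta)>0$ beyond $x_0+2\vartheta$. Lemma \ref{lem:holley} and \eqref{tail} give the claim. This settles the case $x>x_0'$.

Let $x=x_0'$. Since $x_0(\vec n)-x_0'=O(\hbar|\vec u|)$ and $\vec u$ is tight, it suffices to show that
\[
\Theta=\hbar^{-2/3}e^{2L(x_0)/3}(\xi_1-x_0)
\]
converges in law to the largest Airy$_\beta$ point. Let $\Psi=\Psi_0(\Theta)$, where $\Psi_0$ is smooth with compactly supported derivative. We follow $\E_\phi\Psi$ along the path of Section \ref{sec:path}. Note that $\Theta$ is invariant under dilation.

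We have $e^{L(x_0)}\asymp m_0^{-1/2}$. Where $\Psi_0'\ne0$, therefore, $|\xi_1-x_0|\le Cm_0n_0^{-2/3}$, and $v_z(\xi_1)=O(m_0)$ because $v_z(x_1)=0$. So $\partial_{v_z}\Psi=O(n_0^{2/3})$. Inserting $\Psi$ in \eqref{rec} adds an error $O(\hbar n_0^{2/3})=O(\hbar^{1/3})$. Hence the covariances of $\Psi$ with $\X(z)$ and with $\X(z)\X(w)$ are $O(\hbar^{1/3})$.

Now use \eqref{diff} with the transport field. By \eqref{avg}, this field is $O(\mathsf v)$, where $\mathsf v=\sum|\dot x_j|+\sum_{j\ge1,\,\ell_j>0}|\dot\ell_j|/\ell_j$. Identity \eqref{Qv} persists for collapsed bands by continuity, and gives $\hbar^{-2}\operatorname{Cov}(\Psi,Q[v])=O(\hbar^{1/3}\mathsf v)$. By \eqref{transport} at $x_0$, we have $(\partial_t+\partial_v)\Psi=O(\hbar^{2/3}\mathsf v)$. Thus $\frac d{dt}\E_\phi\Psi=O(\hbar^{1/3}\mathsf v)$.

When $\ell_j\le\hbar^3$, we use instead the stretching field from the proof of Proposition \ref{prop:rem}, which gives $\partial_{\ell_j}\E_\phi\Psi=O(\hbar^{-2})$. So $\E_\phi\Psi$ changes by $O(\hbar^{1/3}\log\hbar^{-1})$ along the whole path. At its end, as $N\to\infty$, the top $n_0$ points form a Laguerre ensemble. Since $n_0\to\infty$ with $r$, \cite[Theorem 1.4]{RRV} completes the proof.\qed

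\appendix

\section{Jacobi and Laguerre model integrals}\label{app:selberg}

Let $S_n$ and $T_n$ be the integrals of $\prod_{i<k}(\xi_i-\xi_k)^\beta$ over $n$ ordered points, respectively in $(0,1)$ with weight $1$ and in $(0,\infty)$ with weight $e^{-\beta\xi}$. Selberg's formula gives
\[
S_n=\frac1{n!}\prod_{j=0}^{n-1}\frac{\Gamma(1+jb)^2\,\Gamma(1+(j+1)b)}{\Gamma(2+(n+j-1)b)\,\Gamma(1+b)},\qquad
T_n=\frac{\beta^{-d(n)}}{n!}\prod_{j=0}^{n-1}\frac{\Gamma(1+jb)\,\Gamma(1+(j+1)b)}{\Gamma(1+b)}.
\]
With $A_\beta=2\pi\beta^{b-1}/\Gamma(b)$, define $s_n,t_n$ for $n\ge1$ by
\begin{equation}\label{st}
S_n=s_nA_\beta^n\,4^{-bn^2}\Big(\frac{4n}e\Big)^{(b-1)n}2^{-\chi/2}n^{\frac{\chi-1}4},\qquad
T_n=t_nA_\beta^n\Big(\frac n{2e^{3/2}}\Big)^{bn^2}(2n)^{\frac{\chi-1}6}.
\end{equation}
Binet's formula and Euler--Maclaurin summation give, up to $O(1/n)$,
\begin{align*}
\sum_{j=1}^n\log\Gamma(1+jb)&=\frac{bn^2}2\log\frac{bn}{e^{3/2}}+\frac{b+1}2n\log\frac{bn}e+\frac n2\log2\pi+\frac{\chi+5}{12}\log n+\log(\sqrt{2\pi b}\,\mathsf k),\\
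\sum_{j=n-1}^{2n-2}\log\Gamma(2+jb)&=\frac{3bn^2}2\log\frac{bn}{e^{3/2}}+bn^2\log4+\frac{3(1-b)}2n\log\frac{4bn}e+\frac n2\log2\pi+\frac{13\chi-1}{12}\log2 .
\end{align*}
With Stirling's formula, these yield $s_n=s_\infty+O(1/n)$ and $t_n=t_\infty+O(1/n)$.

In the ensemble defining $T_n$, the bidiagonal model \cite{DE} bounds $\xi_1$ by a constant times the maximum of $2n-1$ chi-square variables, each with at most $\beta n+2$ degrees of freedom. Hence
\begin{equation}\label{tail}
\mathbb P\big(\xi_1>C(n+u)\big)\le e^{-u},\qquad u>0 .
\end{equation}

\section{Correlation inequalities}

The four functions theorem \cite[Theorem 2.1]{KR} states that non-negative functions on $\mathbb R^n$ with $f_1(\xi)f_2(\xi')\le f_3(\xi\vee\xi')f_4(\xi\wedge\xi')$ satisfy $\int f_1\int f_2\le\int f_3\int f_4$. The hypothesis holds when all four functions equal $\prod_{i<k}(\xi_i-\xi_k)_+^\beta$, as one checks factor by factor. The first lemma follows at once, by inserting a non-negative increasing function in $f_1$ and $f_3$.

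\begin{lemma}\label{lem:holley}
Consider two $\beta$-ensembles of $n$ ordered points, with one-point weights $w_1$ and $w_2$. If $w_1(s)w_2(t)\le w_1(s\wedge t)w_2(s\vee t)$ for all $s,t$, then the first is stochastically dominated by the second.
\end{lemma}

The second lemma says that $-\log P$ is $L^\natural$-convex in the sense of \cite{Mu}.

\begin{lemma}\label{lem:convex}
Let $P(\vec k)$ be the probability that the Airy$_\beta$ process has no points in $\cI$, and $k_j$ points to the right of $(x_{2j},x_{2j-1})$ for each $j$. For every integer $a\ge0$, with all operations taken coordinatewise,
\[
P(\vec k)P(\vec k')\le P\big(\vec k\vee(\vec k'-a)\big)\,P\big((\vec k+a)\wedge\vec k'\big).
\]
\end{lemma}

\begin{proof}
It suffices to treat \eqref{dens} with $N$ large. Label a configuration of type $\vec k$ as $\xi_1>\dots>\xi_N$, and one of type $\vec k'$ as $\xi'_{1-a}>\dots>\xi'_{N-a}$. For $1\le i\le N-a$, replace $\xi_i$ by $\xi_i\vee\xi_i'$ and $\xi_i'$ by $\xi_i\wedge\xi_i'$. The new configurations are ordered, avoid $\cI$, and have types $\vec k\vee(\vec k'-a)$ and $(\vec k+a)\wedge\vec k'$.

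The product of the one-point weights is unchanged. The product of the Vandermonde factors does not decrease. To see this, adjoin the points $\xi_i=(1-i)H$ for $1-a\le i\le0$ and $\xi_i'=-iH$ for $N-a<i\le N$. Apply the inequality for $N+a$ points, and let $H\to\infty$. Now apply the four functions theorem in the coordinates $1\le i\le N-a$, and integrate over the remaining ones.
\end{proof}

\end{document}
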